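\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\T{{\mathbb T}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}
\def\F{{\mathcal F}}\def\A{{\mathcal A}}\def\OO{{\mathcal O}}
\def\K{{\mathcal K}}\def\PP{{\mathcal P}}
\def\nr{\operatorname{nr}}\def\tr{\operatorname{tr}}

\begin{document}

\title[Discrete Fourier restriction in three dimensions]{The discrete Fourier restriction to the sphere in three dimensions for large exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bourgain's discrete restriction conjecture in three dimensions for all large $p$ when the sphere has integer radius, and more generally when the eigenvalue has a large square factor. For arbitrary eigenvalues we reach the conjectured exponent up to $O(p^{-3/2})$. The tools are unipotent flows and Linnik's rotations.
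\end{abstract}
\maketitle

\section{Introduction}

Given integers $n\ge 2$ and $\lambda\ge 1$, put $N=\lambda^{1/2}$ and
$$\F_{n,\lambda}=\{\xi\in\Z^n:|\xi|^2=\lambda\}.$$
We write $\T^n=\R^n/\Z^n$ and $e(z)=e^{2\pi iz}$. Bourgain \cite{Bo} predicted the following bound for toral eigenfunctions.

\begin{conjecture}
\label{conj}
If $n\ge 3$, $p\ge\frac{2n}{n-2}$ and $\epsilon>0$, then for all $a_\xi\in\C$
$$\Big\|\sum_{\xi\in\F_{n,\lambda}}a_\xi e(\xi\cdot x)\Big\|_{L^p(\T^n)}\lesssim_\epsilon N^{\frac{n-2}2-\frac np+\epsilon}\|a_\xi\|_{l^2}.$$
\end{conjecture}

When $n\ge 4$ this was proved for large $p$ already in \cite{Bo}. Bourgain and Demeter enlarged the range for $n=4,5$ in \cite{BD1}, and later reached $p\ge\frac{2(n-1)}{n-3}$ by decoupling \cite{BD2}. Pezzi \cite{Pe} removed the $\epsilon$ for $n\ge5$ and $p>\frac{2n}{n-4}$.

None of this applies when $n=3$. Kloosterman's method bounds the minor arc part of $\sum_{\xi\in\F_{n,\lambda}}e(\xi\cdot x)$ by $N^{\frac{n-1}2+\epsilon}$, and in three dimensions this is the trivial bound. Our result concerns this remaining dimension.

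\begin{theorem}
\label{main}
There is an absolute constant $p_0$ for which the following hold.

(i) Let $0<\kappa\le 1$, and assume that $\lambda$ is divisible by a perfect square that is at least $\lambda^\kappa$. Then for $p\ge p_0/\kappa$, $\epsilon>0$ and $a_\xi\in\C$
$$\Big\|\sum_{\xi\in\F_{3,\lambda}}a_\xi e(\xi\cdot x)\Big\|_{L^p(\T^3)}\lesssim_{\epsilon,p,\kappa} N^{\frac12-\frac3p+\epsilon}\|a_\xi\|_{l^2}.$$
In particular, Conjecture \ref{conj} holds for $n=3$ and $p\ge p_0$ on every sphere of integer radius.

(ii) For every $\lambda$, every $2\le p<\infty$ and $a_\xi\in\C$
$$\Big\|\sum_{\xi\in\F_{3,\lambda}}a_\xi e(\xi\cdot x)\Big\|_{L^p(\T^3)}\lesssim_{p} N^{\frac12-\frac3p+\frac{19}{p^{3/2}}}\|a_\xi\|_{l^2}.$$
\end{theorem}

To compare with earlier work, write the exponent as $\frac12-\frac cp$. The conjecture asks for $c=3$. Interpolation between the known $L^4$ and $L^\infty$ bounds gives $c=2$. The best result we know of is due to Mudgal \cite{Mu}, whose incidence estimates give values of $c$ that increase to $\frac52$ as $p\to\infty$. Part (ii) replaces this limit by the optimal one. We do not prove the full conjecture: $p_0$ is very large, and for squarefree $\lambda$ the small loss in (ii) remains.

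Part (i) uses only classical results, the deepest being Deligne's bound. Part (ii) needs many small primes that split in $\Q(\sqrt{-\lambda})$. We get them from the zero-free half-plane for Dirichlet $L$-functions in the recent preprint \cite{OA}, which enters only through Lemma \ref{split}.

For (i) we generate the sphere from a smaller one by the rational rotations with a fixed denominator $R$. These rotations carry an action of $SL_2(\Q_\ell)$, and we use the polynomial drift of its unipotent orbits. The drift argument goes back to Margulis and Ratner. Its effective form, based on a spectral gap, is due to Einsiedler, Margulis and Venkatesh \cite{EMV}; see \cite{EV} and \cite{EMMV} for $\ell$-adic flows in arithmetic problems. Here we compare two frequencies over the same point of the orbit, so no closing lemma is needed.

For (ii) we use the piecewise linear symmetries of $\F_{3,\lambda}$ that underlie Linnik's ergodic method \cite{Li}, \cite{ElMV}. They send a level set to two transverse planes, and adding the two images squares its normalized measure. We then iterate, in the spirit of the flattening argument of Bourgain and Gamburd \cite{BG}.

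Section \ref{sec2} collects the arithmetic facts. The first method occupies sections \ref{sec3} and \ref{sec4}, and the second occupies section \ref{sec5}. Theorem \ref{main} is deduced in section \ref{sec6}, and section \ref{sec7} discusses what is left open.

\section{Some background on lattice points and quaternions}
\label{sec2}

From now on $\F_\lambda=\F_{3,\lambda}$. We write $A\lessapprox B$ if $A\lesssim_\tau N^\tau B$ for all $\tau>0$. A function $F(x)=\sum_{\xi\in\F_\lambda}a_\xi e(\xi\cdot x)$ is called \emph{normalized} if $\|a_\xi\|_{l^2}=1$.

Let $D=D_\lambda$ be the largest number of points of $\F_\lambda$ on a plane. A plane through three of these points has an integral equation with coefficients $O(N^3)$. The divisor bound then gives (see \cite[Lemma 3.1]{Mu})
\begin{equation}
\label{planes}
D\lessapprox 1,\qquad |\F_\lambda|\le 3DN.
\end{equation}
If $F$ is normalized and $v\in\Z^3\setminus\{0\}$, grouping the frequencies by the value of $\xi\cdot v$ shows that $\int_0^1|F(x+tv)|^2dt\le D$. So for each segment $I$ of length at most $10$ parallel to $v$
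\begin{equation}
\label{lines}
\int_I|F|^2\,ds\lesssim D|v|.
\end{equation}

\subsection{Hurwitz quaternions}

Let $\OO$ be the Hurwitz order and $\nr(\alpha)=\alpha\bar\alpha$. The pure quaternions in $\OO$ are identified with $\Z^3$. The following facts are in \cite{Vo}.

All one-sided ideals of $\OO$ are principal. For odd primes $q$ we have $\OO_q:=\OO\otimes\Z_q\cong M_2(\Z_q)$, with $\nr$ corresponding to the determinant. Reduction maps $\OO^\times/\{\pm1\}$ bijectively onto $(\OO/2\OO)^\times$.

For odd $R$ let $\A_R$ consist of those $\alpha\in\OO$ that have norm $R$, are congruent to $1$ modulo $2\OO$, and are not divisible by any integer larger than $1$. The map $\alpha\mapsto\alpha\OO$ identifies $\A_R/\{\pm1\}$ with ${\mathbb P}^1(\Z/R\Z)$. Thus
$$|\A_R|=2R\prod_{q|R}(1+q^{-1}).$$
Let $q$ be an odd prime and let $\zeta\in\OO\setminus q\OO$ satisfy $q\mid\nr(\zeta)$. Then $\zeta$ has rank one modulo $q$. Hence each of the ideals $\zeta\OO+q\OO$ and $\OO\zeta+q\OO$ has a generator in $\A_q$, which is unique up to sign.

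For an invertible quaternion $\alpha$ we define two $3\times3$ matrices by their action on pure quaternions,
$$\gamma(\alpha)v=\alpha v\alpha^{-1},\qquad \rho(\alpha)v=\alpha v\bar\alpha.$$
Over $\R$, $\gamma(\alpha)$ is a rotation whose axis is spanned by $\operatorname{Im}\alpha$.

\begin{lemma}
\label{cover}
Let $R$ be odd.

(a) For $\alpha\in\A_R$ the entries of $\rho(\alpha)$ are integers with no common factor.

(b) Each point of $\F_{R^2\lambda'}$ equals $d\rho(\alpha)\xi'$ for some $d\mid R$, $\alpha\in\A_{R/d}$ and $\xi'\in\F_{\lambda'}$.
\end{lemma}
\begin{proof}
(a) A common prime factor $q$ divides $\det\rho(\alpha)=R^3$. Then $\alpha v\bar\alpha\equiv0\pmod q$ for all pure $v$ and also for $v=1$. This is impossible for nonzero elements $\alpha,\bar\alpha$ of $M_2({\mathbb F}_q)$.

(b) Let $\xi$ be such a point and let $q\mid R$ be prime. If $q$ divides $\xi$, we divide by it. If not, write $\xi\OO+q\OO=\alpha\OO$ with $\alpha\in\A_q$, and $\xi=\alpha\beta$. Conjugation gives $\OO\xi+q\OO=\OO\bar\alpha$. This maximal left ideal is contained in $\OO\beta+q\OO$, which is proper since $q\mid\nr(\beta)$. So $\beta\in\OO\bar\alpha$, and $\xi=\alpha\xi_1\bar\alpha$ with $\xi_1\in\Z^3$.

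Repeating this step, we get $\xi=d\alpha\xi'\bar\alpha$ with $d\nr(\alpha)=R$. An integer factor of $\alpha$ can be absorbed into $d$, and a unit on the right into $\xi'$.
\end{proof}

\subsection{The spectral gap}

Fix $\ell\in\{5,7\}$. For a matrix over $\Q_\ell$, let $\|\cdot\|$ be the largest $\ell$-adic absolute value of its entries. Let $H\cong SL_2(\Q_\ell)$ and $U\cong SL_2(\Z_\ell)$ be the groups of elements of norm one in $\OO\otimes\Q_\ell$ and $\OO_\ell$. For a power $M$ of $\ell$, let $U(M)$ be the kernel of reduction modulo $M$ in $U$. Put
$$\Gamma=\{\beta\in\OO[1/\ell]:\nr(\beta)=1,\ \beta\equiv1\bmod 2\}.$$
For $h\in H$, the right $\OO$-lattice that equals $h\OO_\ell$ at $\ell$ and agrees with $\OO$ at the other primes is principal. It follows that
\begin{equation}
\label{classone}
H=\Gamma U,\qquad \Gamma\cap U=\{\pm1\}.
\end{equation}

By the theorems of Deligne and Jacquet--Langlands, an automorphic representation of our quaternion algebra that is not one dimensional is tempered at all odd primes. We use two standard consequences, for which we refer to \cite{Lu} and \cite{COU}. All invariant measures on compact spaces have mass one.

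\begin{theorem}
\label{gap}
Let $M$ be a power of $\ell$. The following hold with absolute implicit constants.

(a) Let $\Gamma'$ be a congruence subgroup of $\Gamma$. If $\phi\in L^2(\Gamma'\backslash H)$ has mean zero and is right invariant under $U(M)$, then for all $h\in H$
$$|\langle\phi(\cdot\,h),\phi\rangle|\lesssim M^3\|h\|^{-1/2}\|\phi\|_2^2.$$

(b) Let $R$ be coprime to $2\ell$ and let $\alpha_0\in\A_R$. If $\phi:\OO_\ell^\times\to\C$ is bounded by $1$ and depends only on the residue modulo $M$, then
$$\frac1{|\A_R|}\sum_{\alpha\in\A_R}\phi(\alpha)=\int_U\phi(u\alpha_0)\,du+O(M^2R^{-1/3}).$$
\end{theorem}

Part (a) is the bound of \cite{CHH} for tempered matrix coefficients, together with $[U:U(M)]\le M^3$. In (b), averaging over $\A_R$ is a Hecke operator on $(\OO/M\OO)^\times/\{\pm1\}$. Its norm is $O(R^{-1/2+\epsilon})$ on the orthogonal complement of the functions of $\nr$, and evaluating at a point costs at most $M^2$.

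Finally, let $\psi$ be the character of $\Q_\ell$ that is trivial on $\Z_\ell$ and agrees with $e$ on $\Z[1/\ell]$. Let $P$ be a polynomial over $\Q_\ell$ in $k$ variables, with a nonconstant monomial whose coefficient has absolute value at least $M$. Hua's bound for complete exponential sums (see \cite{ACK}) gives
\begin{equation}
\label{hua}
\Big|\int_{\Z_\ell^k}\psi(P(t))\,dt\Big|\lesssim M^{-c},
\end{equation}
where $c>0$ and the implicit constant depend only on $k$ and $\deg P$.

\section{The unipotent approach}
\label{sec3}

We regard $3\times3$ matrices as column vectors with nine entries, with the usual dot product. For $R$ coprime to $2\ell$ define
$$S(\Theta)=\frac1{|\A_R|}\sum_{\alpha\in\A_R}e(\rho(\alpha)\cdot\Theta),\qquad\Theta\in\R^9.$$
The goal of this section is the following estimate, in which the number of cubes does not depend on $R$.

\begin{theorem}
\label{rot}
There is an absolute constant $C_1$ such that for each $K\ge2$ the set $\{\Theta\in\T^9:|S(\Theta)|\ge1/K\}$ can be covered by $K^{C_1}$ cubes of side length $2/R$.
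\end{theorem}

\subsection{The flow}

Let $\A_R^*$ be the set of $\alpha\in\OO[1/\ell]$ of norm $R$ that are congruent to $1$ modulo $2$ and are not divisible by any prime factor of $R$. The group $\Gamma\times\Gamma$ acts on $\A_R^*\times H$ by
$$(\beta,\beta')\cdot(\alpha,h)=(\beta\alpha\beta'^{-1},\beta h).$$
Call the quotient $\Omega$. The group $H$ acts on $\Omega$ by right multiplication in the second variable.

By strong approximation \cite{Vo}, $\Gamma$ maps onto $SL_2(\Z/R\Z)$. So it permutes transitively the ideals $\alpha\OO[1/\ell]$, $\alpha\in\A_R^*$, and $\Gamma\times\Gamma$ is transitive on $\A_R^*$. Thus $\Omega\cong\Gamma'\backslash H$ with $\Gamma'=\Gamma\cap\alpha_0\Gamma\alpha_0^{-1}$, for any $\alpha_0\in\A_R$. This subgroup contains all $\beta\in\Gamma$ with $\beta\equiv1\bmod 2R$, so Theorem \ref{gap}(a) applies to $\Omega$.

On the other hand, we can use \eqref{classone} to choose first $\beta$ with $\beta h\in U$, and then $\beta'$ with $\beta\alpha\beta'^{-1}\in\OO_\ell^\times$. Both choices are unique up to sign. So each $\omega\in\Omega$ has exactly four representatives $(\pm\alpha,\pm u)$ in $\A_R\times U$, and the invariant measure on $\Omega$ is the image of the uniform measure on $\A_R\times U$. The notation $\omega=(\alpha,u)$ will always refer to these representatives.

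Let $\pi(a,b)$ be the $9\times9$ matrix of the map $Z\mapsto\gamma(a)Z\gamma(b)^{-1}$, and let $\pi(h)=\pi(h,h)$. The representation $\gamma$ of $H$ is absolutely irreducible. Therefore the matrices $\pi(a,b)$ with $a,b\in H$ span $M_9(\Q_\ell)$, and the vectors fixed by $\pi(H)$ are the multiples of the identity $I_3$. Let $\Pi$ be the projection $Z\mapsto Z-\frac13\tr(Z)I_3$. It has entries in $\Z_\ell$, and
$$(1-\Pi)\pi(h)=\pi(h)(1-\Pi)=1-\Pi.$$

For $\omega=(\alpha,u)$, $\Theta\in\R^9$ and $W\in M_9(\Q_\ell)$ define
$$g(\omega)=\pi(u,\alpha^{-1}u)\in GL_9(\Z_\ell),$$
$$f_\Theta(\omega)=e(\rho(\alpha)\cdot\Theta),\qquad\chi_W(\omega)=\psi(\tr(g(\omega)W)).$$
Note that $\int_\Omega f_\Theta=S(\Theta)$, that $g(\omega)I_3=\rho(\alpha)/R$, and that $\chi_W$ depends only on $W$ modulo $M_9(\Z_\ell)$. We write $Z\otimes Z'$ for the $9\times9$ matrix with entries $Z_iZ_j'$.

The first lemma describes $f_Z$ along an entire orbit in terms of its data at one point.

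\begin{lemma}
\label{drift}
Let $\omega=(\alpha,u)$ and $Z\in\R^9$. Assume $\rho(\alpha)\otimes Z=E+Y$, where $E$ is an integer matrix and the entries of $Y$ are bounded by $\sigma$. Put $W=g(\omega)^{-1}E$. Then for all $h\in H$
$$|f_Z(\omega h)-\chi_{\pi(h)^{-1}W}(\omega h)|\le10^3\sigma.$$
\end{lemma}
\begin{proof}
We have $\omega h=(\beta\alpha\beta'^{-1},\beta uh)$ for some $\beta,\beta'\in\Gamma$. The matrix $J=\pi(\beta,\beta')$ has entries in $\Z[1/\ell]$ and is orthogonal over $\R$. The definitions give
$$\rho(\beta\alpha\beta'^{-1})=J\rho(\alpha),\qquad g(\omega h)=Jg(\omega)\pi(h).$$
By the first identity $f_Z(\omega h)=e(\tr(JE)+\tr(JY))$, and $|\tr(JY)|\le81\sigma$. By the second,
$$e(\tr(JE))=\psi(\tr(JE))=\psi(\tr(g(\omega h)\pi(h)^{-1}W)).\qedhere$$
\end{proof}

The second lemma says that $\chi_W$ is almost orthogonal to every $f_\Theta$ once $\Pi W$ is large.

\begin{lemma}
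\label{osc}
There is an absolute $c>0$ with the following property. If $M$ is a power of $\ell$, $R\ge M^9$, $\|W\|\le\ell^4M$ and $\|\Pi W\|\ge M$, then for each $\Theta$
$$\Big|\int_\Omega f_\Theta\chi_W\Big|\lesssim M^{-c}.$$
\end{lemma}
\begin{proof}
Since $f_\Theta$ does not depend on $u$, the square of the left side is at most the average over $\alpha\in\A_R$ of
$$\Big|\int_U\psi\big(\tr(\pi(1,\alpha^{-1})\pi(u)W)\big)du\Big|^2.$$
This expression depends only on $\alpha$ modulo $\ell^4M$. We apply Theorem \ref{gap}(b), substitute $\alpha^{-1}=\alpha_0^{-1}v$ and expand the square. Up to an error $O(M^{-1})$, the average becomes
\begin{equation}
\label{triple}
\int_{U^3}\psi(P_{W'}(v,u,u'))\,dv\,du\,du',
\end{equation}
where $W'=\Pi W\pi(1,\alpha_0^{-1})$ and
$$P_{W'}(v,u,u')=\tr\big(\pi(1,v)(\pi(u)-\pi(u'))W'\big).$$
Note that $\Pi W'=W'$ and $\|W'\|\ge M$.

We claim that $P_{W'}$ is nonconstant on $H^3$ whenever $\Pi W'=W'\ne0$. It vanishes for $u=u'$, so if constant it is zero. Taking $u=u'h$ we then find
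$$\tr\big(\pi(u',vu')(\pi(h)-1)W'\big)=0$$
for all $v,u',h\in H$. The matrices $\pi(u',vu')$ span $M_9(\Q_\ell)$, so the columns of $W'$ are fixed by $\pi(H)$. This forces $\Pi W'=0$ and proves the claim.

Let $n_+(t)$ and $n_-(t)$ be the upper and lower unipotent matrices in $H$ with off-diagonal entry $t$. In \eqref{triple} multiply each of $v,u,u'$ on the right by its own factor $n_+(t_1)n_-(t_2)n_+(t_3)$, and average the nine new variables over $\Z_\ell$. This does not change the integral.

These products are Zariski dense in $SL_2$. So for fixed $v,u,u'$ the phase is a nonconstant polynomial of bounded degree in the new variables. Its coefficients are linear in $W'$ and continuous in $(v,u,u')\in U^3$. By compactness, some nonconstant monomial has a coefficient of absolute value $\gtrsim\|W'\|\ge M$. The lemma now follows from \eqref{hua}.
\end{proof}

\subsection{Proof of Theorem \ref{rot}}

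Let $M$ be the power of $\ell$ with $K^{C_0}\le M<\ell K^{C_0}$, where $C_0$ is a large absolute constant. We may assume $R\ge M^9$, since otherwise $M^{81}$ cubes cover $\T^9$.

Call a ball $I\subset\Q_\ell$ \emph{admissible} if, for some power $T\ge M^{200}$ of $\ell$, it has radius $T/(\ell^4M)$ and lies in $\{|t|_\ell\le T\}$. Call $\omega$ \emph{generic for} $\Theta$ if
\begin{equation}
\label{generic}
\Big|\frac1{|I|}\int_I(f_\Theta\chi_W)(\omega n_\pm(t))\,dt-\int_\Omega f_\Theta\chi_W\Big|\le\frac1{10K}
\end{equation}
for both signs, all admissible $I$ and all $W$ with $\|W\|\le\ell^4M$.

The function $f_\Theta\chi_W$ is invariant under $U(\ell^4M)$, whatever the value of $\Theta$. By Theorem \ref{gap}(a), the left side of \eqref{generic} has mean square $O(M^3(T/M)^{-1/2})$ on $\Omega$. There are $O(M)$ balls for each $T$, and $O(M^{81})$ distinct functions $\chi_W$. By Chebyshev's inequality, the points that are not generic for a given $\Theta$ have measure
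$$\lesssim K^2M^{86}\sum_{T\ge M^{200}}T^{-1/2}\lesssim M^{-12}.$$
This measure is less than $1/2$ if $C_0$ is large.

Let $\Theta_1,\ldots,\Theta_m\in\R^9$ satisfy $|S(\Theta_j)|\ge1/K$, and assume they are $1/R$-separated modulo $\Z^9$ in the sup norm. It suffices to show that
\begin{equation}
\label{count}
m\le2(10^4\lceil K\rceil M^{800})^{81}.
\end{equation}
Assume not. Some $\omega=(\alpha,u)$ is generic for at least $m/2$ of the $\Theta_j$. Apply the pigeonhole principle to the corresponding matrices $\rho(\alpha)\otimes\Theta_j$, viewed in $(\R/M^{800}\Z)^{81}$. We find two of these frequencies, $\Theta$ and $\Theta'$, whose difference $Z=\Theta'-\Theta$ satisfies
$$\rho(\alpha)\otimes Z=E+Y,\qquad E\in M^{800}M_9(\Z),\qquad|Y_{ij}|\le\frac1{10^4K}.$$
Put $W=g(\omega)^{-1}E$, so that $\|W\|\le M^{-800}$. There are two cases.

Case 1: $\pi(h)W=W$ for all $h\in H$. The columns of $W$ are then multiples of $I_3$, so those of $E$ are multiples of $\rho(\alpha)$. By Lemma \ref{cover}(a), $E=\rho(\alpha)\otimes Z_0$ with $Z_0\in\Z^9$. Hence $Y=\rho(\alpha)\otimes(Z-Z_0)$. Some entry of $\rho(\alpha)$ has size at least $R/2$, so $|Z-Z_0|_\infty<1/R$. This contradicts the separation.

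Case 2: $W$ is not fixed by $H$. The two unipotent groups generate $H$, so for one choice of sign
$$W(t)=\pi(n_\pm(t))^{-1}W=\sum_{j=0}^4t^jW_j$$
is nonconstant. Its coefficients satisfy $\|W_j\|\le M^{-800}$. A nonzero polynomial of degree at most four does not vanish on all of ${\mathbb F}_\ell$. So for each power $T$ of $\ell$
$$\max_{|t|_\ell\le T}\|W(t)\|=\max_jT^j\|W_j\|.$$
Take the least $T$ for which this is at least $M$, and let $t_0$ attain the maximum. Then
$$T\ge M^{200},\qquad M\le\|W(t_0)\|\le\ell^4M.$$
Since $(1-\Pi)W(t_0)=(1-\Pi)W$ is integral, we also have $\|\Pi W(t_0)\|\ge M$.

Let $I$ be the admissible ball of radius $T/(\ell^4M)$ around $t_0$. For $t\in I$
$$\|W(t)-W(t_0)\|\le\frac{|t-t_0|_\ell}{T}\max_jT^j\|W_j\|\le1,$$
and so $\chi_{W(t)}=\chi_{W(t_0)}$. Since $f_{\Theta'}=f_\Theta f_Z$, Lemma \ref{drift} gives
$$|f_{\Theta'}(\omega n_\pm(t))-(f_\Theta\chi_{W(t_0)})(\omega n_\pm(t))|\le\frac1{10K},\qquad t\in I.$$
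We average over $I$ and use \eqref{generic} for both $f_{\Theta'}\chi_0$ and $f_\Theta\chi_{W(t_0)}$. Together with Lemma \ref{osc} this yields
$$\frac1K\le|S(\Theta')|\le\frac3{10K}+O(M^{-c}),$$
which is false for large $C_0$. This proves \eqref{count} and the theorem. \qed

\section{Level set estimates in the presence of a square factor}
\label{sec4}

We now pass from rotations to spheres. The link is a version of a classical lemma of Vinogradov.

\begin{lemma}
\label{vin}
Let $N'\ge1$, $0<16\sigma\le\delta\le1$ and $\theta\in\R$. Consider those $x\in\T$ such that $\operatorname{dist}(kx-\theta,\Z)\le\sigma$ for at least $\delta N'$ integers $0<|k|\le N'$. They form a set of measure $O(\delta^{-3}\sigma/N')$.
\end{lemma}
\begin{proof}
If $\delta N'<2$, the union bound $4N'\sigma$ is enough. Otherwise two of the integers $k$ differ by some $1\le d\le4/\delta$, and $s=\operatorname{dist}(dx,\Z)\le2\sigma$.

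Assume $s>0$. Along a residue class modulo $d$, the points $kx-\theta$ move around $\T$ in steps of size $s$. They pass through $[-\sigma,\sigma]$ at most $2sN'/d+2$ times, and each passage accounts for at most $4\sigma/s$ values of $k$. Hence
$$\delta N'\le8\sigma N'+8d\sigma/s.$$
So $s/d\le16\sigma/(\delta N')$, and this also holds when $s=0$. Thus $x$ is within $16\sigma/(\delta N')$ of one of $O(\delta^{-2})$ fractions.
\end{proof}

Fix $\lambda'\ge1$ and put $N'=\lambda'^{1/2}$. For $R$ coprime to $2\ell$ define
$$\K_R(x)=\sum_{\alpha\in\A_R}\sum_{\xi'\in\F_{\lambda'}}e(\rho(\alpha)\xi'\cdot x)=|\A_R|\sum_{\xi'\in\F_{\lambda'}}S(x\xi'^{T}).$$

\begin{proposition}
\label{kernel}
There is an absolute constant $C_2\ge1$ with the following property. If $\epsilon>0$, $RN'$ is large in terms of $\epsilon$, and $(RN')^\epsilon\le K\le R^{1/C_2}$, then
$$|\{x\in\T^3:|\K_R(x)|\ge RN'/K\}|\le K^{C_2}(RN')^{-3}.$$
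\end{proposition}
\begin{proof}
We may assume that $K$ is large and that
$$|\A_R|\le KR,\qquad|\F_{\lambda'}|\le KN',\qquad3D_{\lambda'}\le K.$$
For $x$ in our set we have $\sum_{\xi'}|S(x\xi'^T)|\ge N'K^{-2}$. So $|S(x\xi'^T)|\ge K^{-4}$ for at least $N'K^{-3}$ points $\xi'$.

Use Theorem \ref{rot} to cover $\{|S|\ge K^{-4}\}$ by $K^{4C_1}$ cubes. One of them contains $x\xi'^T$ for at least $N'K^{-4C_1-3}$ points $\xi'$. For some index $j$, at least a third of these points have $\xi_j'\ne0$, and each value of $\xi_j'$ occurs at most $D_{\lambda'}$ times.

Let $\Theta$ be the center of this cube. Then each coordinate $x_i$ satisfies the condition in Lemma \ref{vin}, with
$$\theta=\Theta_{ij},\qquad\sigma=1/R,\qquad\delta=K^{-4C_1-4}.$$
Note that $16\sigma\le\delta$ if $C_2$ is large. Summing over the cubes and over $j$, we bound the measure by $O(K^{4C_1}\delta^{-9}(RN')^{-3})$.
\end{proof}

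\section{Level set estimates using Linnik's rotations}
\label{sec5}

In this section $\lambda$ is arbitrary, with $\F_\lambda$ nonempty. Define
$$m(K)=\sup_FN^3\,|\{x\in[0,1]^3:|F(x)|^2\ge N/K\}|,$$
where $F$ runs over the normalized functions. We will prove the following inequality.

\begin{proposition}
\label{square}
If $\epsilon>0$, $N$ is large in terms of $\epsilon$, and $K\ge N^\epsilon$, then
$$m(K)^2\le K^{26}\,m(K^{8+\epsilon}).$$
\end{proposition}

Call an odd prime $q$ \emph{split} if $-\lambda$ is a nonzero square modulo $q$.

\begin{lemma}
\label{split}
If $N$ is large in terms of $\epsilon$ and $L\ge N^\epsilon$, there are at least $L/(3\log L)$ split primes up to $L$.
\end{lemma}
\begin{proof}
By \cite{OA}, no Dirichlet $L$-function vanishes in the half-plane $\operatorname{Re}s>7/8$. We apply this to the nonprincipal character $\chi=\left(\frac{-4\lambda}{\cdot}\right)$. The explicit formula \cite[Chapters 19 and 20]{Da} gives
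$$\sum_{q\le L}\chi(q)\log q=O(L^{7/8}\log^2(\lambda L)).$$
Comparison with the prime number theorem ends the proof.
\end{proof}

For each split $q$ fix an integer $y_q$ with $y_q^2\equiv-\lambda\pmod q$. Given $\xi\in\F_\lambda$, let $\alpha=\alpha_{q,\xi}\in\A_q$ generate the left ideal $\OO(y_q+\xi)+q\OO$. Following Linnik, put
$$\tau_q\xi=\gamma(\alpha_{q,\xi})\xi.$$
If $y_q+\xi=\beta\alpha$, then $y_q+\tau_q\xi=\alpha\beta$, so $\tau_q\xi\in\F_\lambda$. Moreover $\alpha$ generates $(y_q+\tau_q\xi)\OO+q\OO$, so $\tau_q\xi$ determines $\pm\alpha$ and hence $\xi$. Thus $\tau_q$ is a permutation of $\F_\lambda$.

We also need the geometry of a difference of two rotations. Let $\alpha\in\A_q$ and $\alpha'\in\A_{q'}$ with distinct primes $q,q'\le L$, and put $A=\gamma(\alpha)-\gamma(\alpha')$. The vector $v=\operatorname{Im}(\bar\alpha'\alpha)$ lies in $\Z^3$ and has length at most $L$. It is nonzero since $qq'$ is not a square. It spans the kernel of $A$, and the two nonzero singular values of $A$ equal
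\begin{equation}
\label{sing}
2|v|/\sqrt{qq'}\in[L^{-1},2].
\end{equation}
Likewise, the kernel of $A^T$ is spanned by the integer vector $\operatorname{Im}(\alpha\bar\alpha')$, of length at most $L$.

\begin{proof}[Proof of Proposition \ref{square}]
Since $m$ is nondecreasing and bounded by $N^3$, we may assume $K\le N^{1/5}$. By Lemma \ref{split} there is a set $\PP$ of $\lceil20D^2K\rceil$ split primes, all bounded by some $L\lessapprox K$.

Let $X=\{x\in[0,1]^3:|F(x)|^2\ge N/K\}$ for a normalized $F$, and assume $|X|>0$. Let $\mu$ be the uniform probability measure on $X$, and write $\widehat\mu(\eta)=\int e(\eta\cdot x)d\mu$. The numbers
$$b(\xi)=\int\frac{\overline{F(x)}}{|F(x)|}e(\xi\cdot x)\,d\mu$$
satisfy $\sum a_\xi b(\xi)\ge(N/K)^{1/2}$, so $\sum_{\xi\in\F_\lambda}|b(\xi)|^2\ge N/K$. Put $t(\xi)=\sum_{q\in\PP}|b(\tau_q\xi)|^2$. As the $\tau_q$ are permutations,
$$\sum_{\xi\in\F_\lambda}t(\xi)\ge20D^2N.$$

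Call $\xi$ \emph{good} if $t(\xi)\ge D+2$ and $\xi$ is not parallel to a nonzero integer vector of length at most $L$. The points that fail the first condition contribute at most $9D^2N$ to the last sum. Those that fail the second contribute $O(L^3|\PP|)\lessapprox N^{4/5}$. Therefore
\begin{equation}
\label{good}
\sum_{\xi\text{ good}}t(\xi)\ge N.
\end{equation}

\medskip
Step 1: Finding two planes. Fix a good $\xi$, and write
$$t=t(\xi),\qquad\gamma_q=\gamma(\alpha_{q,\xi}),\qquad z_q=t^{-1/2}|b(\tau_q\xi)|,$$
$$G_{q,q'}=|\widehat\mu((\gamma_q-\gamma_{q'})\xi)|.$$
Then $\sum z_q^2=1$ and $t^{1/2}=\sum z_q|b(\gamma_q\xi)|$. The Cauchy--Schwarz inequality in $L^2(\mu)$ gives
$$t\le\sum_{q,q'}z_qz_{q'}G_{q,q'}=1+\sum_ws_w.$$
Here $w$ runs over the lines that arise as kernels of some $\gamma_q-\gamma_{q'}$ with $q\ne q'$, and $s_w$ collects the terms with kernel $w$.

Fix such a line $w=\R v$, and split $\PP$ into classes according to the value $v^*=\gamma_qv$. Within a class, the points $\gamma_q\xi$ lie on the plane $\{\eta:\eta\cdot v^*=\xi\cdot v\}$. They are distinct, because a rotation is determined by the images of the independent vectors $v$ and $\xi$. So each class has at most $D$ elements. Only pairs from a common class appear in $s_w$, whence $s_w\le D$. It follows that
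$$\sum_{w\ne w'}s_ws_{w'}\ge(t-1)(t-1-D)\ge t/2.$$
Another application of Cauchy--Schwarz gives
$$\sum G_{q_1,q_2}^2G_{q_3,q_4}^2\ge t^2/4\ge t/2,$$
where the sum is over the quadruples for which $\gamma_{q_1}-\gamma_{q_2}$ and $\gamma_{q_3}-\gamma_{q_4}$ have distinct one dimensional kernels.

We now sum over good $\xi$, use \eqref{good}, and group the terms according to the four quaternions involved. There are at most $(2(L+1)|\PP|)^4\lessapprox K^8$ groups. We obtain two differences of rotations $A,A'$, with distinct kernels $\R v$ and $\R v'$, such that
\begin{equation}
\label{twoplanes}
\sum_{\xi\in\F_\lambda}|\widehat\mu(A\xi)\widehat\mu(A'\xi)|^2\gtrapprox NK^{-8}.
\end{equation}
Here $v,v'$ are integer vectors of length at most $L$.

\medskip
Step 2: Adding the planes. Let $\nu$ and $\nu'$ be the images of $\mu$ under $A^T$ and $A'^T$. They are supported on the planes $v^\perp$ and $v'^\perp$, inside the ball of radius $4$. The Fourier transform of $\nu*\nu'$ is the product appearing in \eqref{twoplanes}. By duality, some normalized $F'$ satisfies
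\begin{equation}
\label{dual}
\int|F'|\,d(\nu*\nu')\gtrapprox N^{1/2}K^{-4}.
\end{equation}

By \eqref{lines}, $X$ meets each line parallel to the kernel of $A^T$ or $A'^T$ in a set of length $O(DLK/N)$. In view of \eqref{sing}, the measures $\nu,\nu'$ have planar densities $\phi,\phi'$ bounded by some
$$B\lessapprox\frac{K^4}{N|X|}.$$

The two planes meet along the integer vector $v\times v'$, whose length is between $1$ and $L^2$. In particular, the sine of their angle is at least $L^{-2}$. For a line $I\subset v^\perp$ parallel to $v\times v'$, put $\Phi(I)=\int_I\phi\,ds$. Call $I$ \emph{heavy} if $\Phi(I)>BK^{11}/N$. For a heavy line and any $y\in\R^3$, \eqref{lines} gives
$$\int_I|F'(x+y)|\phi(x)\,ds\lessapprox K(B\Phi(I))^{1/2}\le N^{1/2}K^{-9/2}\Phi(I).$$
So the heavy lines contribute $\lessapprox N^{1/2}K^{-9/2}$ to \eqref{dual}. Since $K\ge N^\epsilon$, \eqref{dual} remains true with $\nu$ replaced by its restriction $\nu_0$ to the other lines.

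Let $X'=\{x\in\R^3:|x|\le8,\ |F'(x)|^2\ge NK^{-8-\epsilon}\}$. The complement of $X'$ also makes a negligible contribution, and $\|F'\|_\infty\lessapprox N^{1/2}$. Therefore
$$\nu_0*\nu'(X')\gtrapprox K^{-4}.$$
Up to the sine of the angle, the density of $\nu_0*\nu'$ at a point $y$ is an integral of $\phi(x)\phi'(y-x)$ along one line that is not heavy, or else zero. So this density is at most
$$L^2B^2K^{11}/N\lessapprox K^{21}N^{-3}|X|^{-2}.$$
By periodicity $|X'|\lesssim N^{-3}m(K^{8+\epsilon})$. Combining the last three bounds gives
$$(N^3|X|)^2\lessapprox K^{25}m(K^{8+\epsilon}).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{sec6}

We may assume that $N$ is large and, by \eqref{planes}, that $p$ is finite. Put $r=p/2$. Both parts use the following observation. Let $G$ be a function on $\T^3$ with $\|G\|_\infty\lessapprox V$, and let $B\ge N^{-3}$. Assume that for each small $\epsilon>0$ and all large $N$
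\begin{equation}
\label{level}
|\{|G|\ge V/K\}|\le BK^r\quad\text{whenever }K\ge N^\epsilon.
\end{equation}
Then summing over dyadic $K\in[N^\epsilon,N^3]$ and letting $\epsilon\to0$ gives $\|G\|_r^r\lessapprox V^rB$.

\medskip
We begin with (i), and take $p_0=48C_2$. Let $Q^2\mid\lambda$ with $Q\ge N^\kappa$, and let $2^a$ be the largest power of $2$ dividing $Q$. We have $\F_\lambda=2^a\F_{\lambda/4^a}$. So if $2^a\ge Q^{1/2}$, then $|\F_\lambda|\lessapprox N^{1-\kappa/2}$ and the trivial $L^\infty$ bound suffices.

Otherwise the odd part of $Q$ exceeds $Q^{1/2}$. Remove from it the full power of $5$ or the full power of $7$, whichever is smaller. For the corresponding $\ell\in\{5,7\}$ we get
$$\lambda=R^2\lambda',\qquad\gcd(R,2\ell)=1,\qquad R\ge N^{\kappa/4}.$$
Define
$$\K(x)=\sum_{d|R}\K_{R/d}(dx).$$
Its Fourier coefficients are nonnegative, and by Lemma \ref{cover}(b) they are at least $1$ on $\F_\lambda$. By Young's inequality
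$$\sum_{\xi\in\F_\lambda}|\widehat f(\xi)|^2\le\langle\K*f,f\rangle\le\|\K\|_r\|f\|_{p'}^2.$$
By duality and the divisor bound, it remains to prove that for each $d\mid R$
\begin{equation}
\label{goal}
\|\K_{R/d}\|_r\lessapprox N^{1-3/r}.
\end{equation}

We always have $\|\K_{R/d}\|_\infty\lessapprox N/d$. If $d\ge R^{1/2}$ this implies \eqref{goal}, since $r\ge24/\kappa$. If $d<R^{1/2}$, then $R/d\ge N^{\kappa/8}$. We claim that \eqref{level} holds for $G=\K_{R/d}$, $V=N/d$ and $B=V^{-3}$. For $K\le(R/d)^{1/C_2}$ this follows from Proposition \ref{kernel}. For larger $K$ it is trivial, as $r\ge24C_2/\kappa$ gives $K^r\ge N^3$. Thus $\|\K_{R/d}\|_r^r\lessapprox(N/d)^{r-3}$, and \eqref{goal} follows.

\medskip
We turn to (ii). For $p<10$ it follows from the $L^\infty$ bound. Otherwise choose $k\ge0$ with $10\cdot4^k\le p<10\cdot4^{k+1}$. Apply Proposition \ref{square} $k$ times and then use $m\le N^3$. For $K\ge N^\epsilon$ we get
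$$\log m(K)\le3\cdot2^{-k}\log N+13\sum_{j<k}(4+\epsilon/2)^j\log K.$$
If $\epsilon$ is small, the coefficient of $\log K$ is at most $5\cdot4^k\le r$. So for each normalized $F$, \eqref{level} holds with $G=|F|^2$, $V=N$ and $B=N^{3\cdot2^{-k}-3}$. Therefore
$$\|F\|_p^p\lessapprox N^{\frac p2-3+3\cdot2^{-k}}.$$
Since $3\cdot2^{-k}<3\sqrt{40/p}<19/\sqrt p$, the proof is complete. \qed

\begin{remark}
Take $a_\xi=1$. Under the hypothesis of (i), for $s\ge p_0/\kappa$ and each $v\in\Z^3$ the equation
$$\xi_1+\ldots+\xi_s=v,\qquad\xi_i\in\F_\lambda,$$
has $O(N^{s-3+\epsilon})$ solutions. The sums lie in a ball with $O(N^3)$ lattice points, so the exponent cannot be lowered when $|\F_\lambda|\gtrapprox N$. For general $\lambda$, part (ii) gives $O(N^{s-3+19/\sqrt s+\epsilon})$ solutions. The problem of finding sharp bounds for $v=0$ was raised by Benatar and Maffucci \cite{BM}. The exponents in \cite{BM} and \cite{Mu} stay above $s-\frac52$.
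\end{remark}

\begin{remark}
A shell of radius $N$ and width $\delta\in[N^{-1},1]$ contains $O(N\delta)$ of our spheres. By (ii) and Cauchy--Schwarz, the corresponding spectral projector maps $L^2(\T^3)$ to $L^p(\T^3)$ with norm $O(\delta^{1/2}N^{1-3/p+19p^{-3/2}})$. For $p\ge6$ this is the bound conjectured by Germain and Rydin Myerson \cite{GM}, apart from the last term in the exponent. See \cite{GMP} for earlier work on this problem in three dimensions.
\end{remark}

\section{Remaining questions}
\label{sec7}

The first question is whether (i) holds without the square factor. Section \ref{sec3} works because the stabilizer of a point on a sphere in four dimensions is semisimple. For squarefree $\lambda$ the only available symmetries come from the stabilizer of a point in three dimensions. This is a torus, and it has no unipotent elements. Iterating Proposition \ref{square} cannot close the gap, since each step doubles $\log m$ while multiplying $\log K$ by eight. What is needed is the bound $m(K)\lessapprox K^C$.

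The second question concerns the size of $p_0$. We have made no attempt to optimize it, and the pigeonhole argument in $81$ dimensions is clearly wasteful. However, even the optimal $L^3$ bound for the kernel, $\|\K\|_3\lessapprox1$, that Young's inequality would require at $p=6$ is unavailable, since $\|\K\|_2\ge|\F_\lambda|^{1/2}$. So the critical case of Conjecture \ref{conj} needs more than moment bounds for the kernel.

\end{document}
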